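\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\house}{house}

\title[Minimal polynomials of symmetric matrices]{Minimal polynomials of integer symmetric matrices cannot be recognised by an algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that no algorithm can decide whether a given polynomial is the minimal polynomial of an integer symmetric matrix, even when the polynomial is irreducible. So no decidable criterion can replace the false conjecture of Estes and Guralnick. We deduce that it is also undecidable whether a given finite union of intervals contains all the eigenvalues of some integer symmetric matrix. We then find an irreducible polynomial that is not a minimal polynomial, although its roots can make up all but an arbitrarily small proportion of the eigenvalues of such a matrix.
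\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be the minimal polynomial of an integer symmetric matrix. Then $f$ is monic, its coefficients are integers, and its roots are real and distinct. This paper is about the converse problem, of saying which polynomials with these three properties occur. For irreducible $f$, this is the same as asking whether some power of $f$ is the characteristic polynomial of an integer symmetric matrix.

In 1992 Estes \cite{Es} showed that every totally real algebraic integer is an eigenvalue of an integer symmetric matrix, if other eigenvalues are allowed as well (see also \cite{Sa}). Estes and Guralnick \cite{EG} then proved that every polynomial with the three properties is a minimal polynomial if its degree is at most $4$, and conjectured the same for all degrees. Dobrowolski \cite{Do} refuted this, by showing that an irreducible minimal polynomial of degree $n$ has discriminant at least $n^n$. Further obstructions have come from the span of the roots \cite{Mc}, the Mahler measure \cite{MS2}, the trace \cite{MY1} and interlacing \cite{Ya}, and there are counterexamples of every degree at least $6$ \cite{MY2}. In some narrow ranges the matrices themselves have been listed. McKee and Smyth did this for eigenvalues in $[-2,2]$ in \cite{MS1}, and for spectral radius less than $2.019$ in \cite{MS2}. What has been missing is a criterion that applies to every polynomial.

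In this paper we show that there is no such criterion: the problem is algorithmically undecidable (Theorem \ref{T-undec}). The reason is that a single equation $f(X)=0$, in one unknown integer symmetric matrix of unspecified size, can simulate the search for a finite quotient of a finitely presented group (Theorem \ref{T-group}). It follows that the analogue for finite unions of intervals of the problem solved in \cite{MS1} is undecidable too (Theorem \ref{T-int}). The construction also gives a polynomial that can be realised approximately but not exactly (Theorem \ref{T-almost}).

The undecidability comes from a theorem of Slobodskoi \cite{Slb}, in the form given by Bridson and Wilton \cite{BW}. Cutting a presentation into short overlapping relations, with a distinguished role for $-I$, is familiar from the work of Slofstra \cite{Slf}. Our main task is to carry these noncommutative relations into the ring $\Z[x]/(f)$, which is commutative and has one generator. Here the classification in \cite{MS1} is an essential tool. It shows that certain charged paths are rigid, and this lets us use their eigenvalues as if they were independent variables. Other borrowed ideas are credited where they are used.

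Throughout, matrices are finite and nonempty unless we say otherwise, and ring homomorphisms preserve $1$.

\section{Strong equivalence, and representations of orders}

Write $\Sym_k(R)$ for the set of symmetric $k\times k$ matrices over a ring $R$, and $O_k(\Z)$ for the group of signed permutation matrices. As in \cite{MS1}, matrices that are conjugate under $O_k(\Z)$ are \emph{strongly equivalent}, and a symmetric matrix is \emph{indecomposable} if its underlying graph is connected. The \emph{house} of an algebraic integer is the largest modulus of its conjugates.

The \emph{charged path} $P_n^-$ is the $n\times n$ tridiagonal matrix with diagonal $(-1,0,\dots,0)$ and with all entries next to the diagonal equal to $1$. Changing its last diagonal entry to $1$ gives $P_n^\pm$. We need the following part of the classification of McKee and Smyth.

\begin{lemma}[{\cite[Theorem 6 and Table 2]{MS1}}]\label{L:MS}
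The characteristic polynomial $\chi$ of $P_n^-$ satisfies $z^n\chi(z+1/z)=(z^{2n+1}-1)/(z-1)$. An indecomposable integer symmetric matrix with $n>4$ rows, a nonzero diagonal entry, and all its eigenvalues in $(-2,2)$ is strongly equivalent to $P_n^-$, $-P_n^-$ or $P_n^\pm$.
\end{lemma}

The formula shows that $\chi$ has $n$ distinct roots in $\Fb_2$, so its discriminant is odd.

By an \emph{order} we mean a subring of finite index in the ring of integers of a totally real number field. A \emph{representation} of a commutative ring $R$ is a homomorphism $R\to M_N(\Z)$, for some $N\ge1$, whose image consists of symmetric matrices. Thus the minimal polynomial of a totally real algebraic integer $\alpha$ is the minimal polynomial of an integer symmetric matrix if and only if $\Z[\alpha]$ has a representation.

\begin{lemma}\label{L:tower}
Let $h\in R[x]$ be monic, and let $X\in\Sym_k(R)$ satisfy $h(X)=0$. If $R$ has a representation, then so does $R[x]/(h)$.
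\end{lemma}
\begin{proof}
Send $g\in R[x]$ to $g(X)$, and then replace each entry by the symmetric block that represents it.
\end{proof}

\section{Main results}

\begin{theorem}[``Minimal polynomials'']\label{T-undec}
There is no algorithm that decides whether a given monic irreducible $f\in\Z[x]$, with all its roots real, is the minimal polynomial of an integer symmetric matrix.

Further, no computable function of $f$ bounds the size of the smallest such matrix, when one exists.
\end{theorem}

We deduce this from a more precise statement. Say that an element of a group \emph{survives} if it has nontrivial image in some finite quotient.

\begin{theorem}[``From groups to polynomials'']\label{T-group}
There is an algorithm that takes a finite presentation of a group $\Gamma$ and a word $\gamma$ in its generators, and produces a monic irreducible $f\in\Z[x]$, with all its roots real, such that the following are equivalent:
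\begin{enumerate}
\item[(i)] $f$ is the minimal polynomial of an integer symmetric matrix;
\item[(ii)] $\gamma$ survives.
\end{enumerate}
\end{theorem}

\begin{theorem}[``Unions of intervals'']\label{T-int}
There is no algorithm that decides, for a given finite union of closed intervals with rational endpoints, whether some integer symmetric matrix has all its eigenvalues in that set.
\end{theorem}

Our last result shows that some failures cannot be detected by any test that tolerates a small proportion of stray eigenvalues.

\begin{theorem}[``Almost minimal polynomials'']\label{T-almost}
There is a monic irreducible $f\in\Z[x]$, with all its roots real, that is not the minimal polynomial of any integer symmetric matrix, but has both of the following properties.
\begin{enumerate}
\item[(i)] $f(X)=0$ for some infinite integer symmetric matrix $X$ with boundedly many nonzero entries in each row.
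\item[(ii)] For each $\delta>0$ there is an integer symmetric matrix whose eigenvalues all lie between the least and greatest roots of $f$, and a proportion at least $1-\delta$ of whose eigenvalues, counted with multiplicity, are roots of $f$.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{T-group} has four steps. Section \ref{S:tri} turns $\Gamma$ and $\gamma$ into a system of equations of length three. Section \ref{S:pencil} turns these into one equation for a linear pencil of symmetric matrices. Section \ref{S:order} replaces the variables of the pencil by cyclotomic integers, giving an order. Section \ref{S:mono} enlarges this order to one of the form $\Z[\alpha]$.

\section{Simplifications}\label{S:tri}

A \emph{triangle system} consists of three disjoint finite sets of unknowns $\mathcal U_1,\mathcal U_2,\mathcal U_3$ and finitely many equations $u_1u_2u_3=\pm I$ with $u_s\in\mathcal U_s$. A \emph{solution} is an assignment of elements of $O_k(\Z)$ to the unknowns, for some $k\ge1$, that satisfies the equations.

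\begin{lemma}\label{L:tri}
From $\Gamma$ and $\gamma$ one can compute a triangle system that has a solution if and only if $\gamma$ survives.
\end{lemma}
\begin{proof}
Regard the generators of $\Gamma$, and two further letters $v,w$, as unknown signed permutation matrices. Impose the equations
\begin{equation}\label{E-rel}
\varrho=I\ \text{ for each relator }\varrho,\qquad [v,w]=I,\qquad [\gamma v\gamma^{-1},w]=-I.
\end{equation}
A solution gives a homomorphism from $\Gamma$ to a finite group $O_k(\Z)$, and the last two equations show that $\gamma$ is not sent to $I$.

Conversely, suppose that $\gamma\ne1$ in some finite quotient. Take one basis vector for each finite subset $Z$ of this quotient, and let $\Gamma$ act by left translation. Let $v$ change the sign of the basis vectors with $1\in Z$, and let $w$ replace $Z$ by its symmetric difference with $\{\gamma\}$. Then $w$ commutes with $v$. It anticommutes with $\gamma v\gamma^{-1}$, which changes the sign of the basis vectors with $\gamma\in Z$. So \eqref{E-rel} holds.

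Now add an unknown $e$ to stand for $I$, and an unknown for each initial segment of the left sides of \eqref{E-rel}. For each unknown $u$, add a partner $\bar u$ to stand for its inverse, with $\bar e=e$. Then \eqref{E-rel} is equivalent to $e=I$ together with a list of equations $uu'u''=\pm I$. We include in this list all orderings of $u\bar ue=I$, for every $u$. Make three copies $u_1,u_2,u_3$ of each unknown, and replace each listed equation by $u_1u_2'u_3''=\pm I$. Any solution of \eqref{E-rel} gives a solution of this triangle system.

Given a solution of the triangle system, we may replace every $u_s$ by $h_su_sh_{s+1}^{-1}$, where $h_1=h_4=I$, $h_2=e_1$ and $h_3=e_1e_2$. Since $e_1e_2e_3=I$, this makes $e_1=e_2=e_3=I$. Then $u_1\bar u_2e_3=e_1\bar u_2u_3=I$ gives $u_1=u_3$, and $\bar u_1u_2e_3=\bar u_1e_2u_3=I$ gives $u_2=u_3$. So we recover a solution of \eqref{E-rel}.
\end{proof}

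\section{From triangle systems to pencils}\label{S:pencil}

Fix a triangle system with equations
\[
u_{j1}u_{j2}u_{j3}=\varepsilon_jI\qquad(j=1,\dots,r).
\]
Each equation is easy to solve on its own. We give each one its own subspace, and use congruences modulo $3$ to force the separate solutions to agree.

\subsection{The pencil}
Put $q=3^r$ and $d=3q$. The group $G=S_3^r$ acts on $\Z^q=(\Z^3)^{\otimes r}$, and we identify its elements with permutation matrices. Let $J_j$ act as the all-ones matrix on the $j$th tensor factor and as the identity on the others. Define
\[
E_j=(3I-J_j)\prod_{l\ne j}J_l,\qquad \pi_j=E_j/q\quad(1\le j\le r),\qquad \pi_0=I-\pi_1-\dots-\pi_r.
\]
The $\pi_j$ are mutually orthogonal projections. They commute with $G$ and lie in its rational span. For $j\ge1$ the image of $\pi_j$ is an absolutely irreducible representation of $G$ of dimension $2$. The entries of $E_j$ take the two values $2$ and $-1$, so
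\begin{equation}\label{E-cong}
\text{every entry of every $E_j$ is congruent to $-1$ modulo $3$.}
\end{equation}

Write $e_{ab}$ for a matrix unit, and read subscripts $s\in\{1,2,3\}$ modulo $3$. Put $\varepsilon_{j1}=\varepsilon_{j2}=1$ and $\varepsilon_{j3}=\varepsilon_j$, and define $d\times d$ matrices
\[
C_{js}=\varepsilon_{js}(e_{s,s+1}+e_{s+1,s})\otimes E_j.
\]
Let $B_1,\dots,B_m\in\Sym_d(\Q)$ be the following list:
\begin{enumerate}
\item[(a)] $I_3\otimes g$, for each $g\in G$ of order $2$;
\item[(b)] $e_{ss}\otimes I_q$, for $s=1,2,3$;
\item[(c)] all the $C_{js}$;
\item[(d)] $(C_{js}-C_{ls})/3$, whenever $j<l$ and $u_{js}$, $u_{ls}$ are the same unknown;
\item[(e)] $q^2$ times each member of a basis of $\Sym_d(\Z)$, each listed twice.
\end{enumerate}
For variables $\eta=(\eta_1,\dots,\eta_m)$, put
\[
B(\eta)=\eta_1B_1+\dots+\eta_mB_m,\qquad F(t,\eta)=\det(tI-B(\eta)).
\]
Let $\Delta(\eta)$ be the discriminant of $F$ with respect to $t$.

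\begin{lemma}\label{L:F}
The form $F$ has integer coefficients and is irreducible over $\Q$. If any one $\eta_i$ is set to $0$, then $\Delta$ remains nonzero modulo $2$.
\end{lemma}
\begin{proof}
The lattice $\mathcal L=\sum_{j=0}^r(I_3\otimes\pi_j)\Z^d$ satisfies $q\mathcal L\subseteq\Z^d\subseteq\mathcal L$. It is mapped into itself by the matrices (a), (b) and (e), and by each $C_{js}/3$. So $F$ has integer coefficients. Since the $B_i$ span $\Sym_d(\Q)$, the form $F$ comes from the generic symmetric determinant by a surjective linear substitution, and so is irreducible. Finally, with any one $\eta_i$ equal to $0$ we can still choose integers $\eta$ with $B(\eta)=q^2P_d^-$, and then $\Delta(\eta)$ is odd.
\end{proof}

An \emph{integer pencil} for $F$ is a matrix $A(\eta)=\sum\eta_iA_i$, with $A_1,\dots,A_m\in\Sym_N(\Z)$ for some $N$, such that $F(A(\eta),\eta)=0$ identically in $\eta$. This is an integral version of a representation of the generalised Clifford algebra of Netzer and Thom \cite{NT}. The rest of this section proves the following.

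\begin{proposition}\label{P:pencil}
The form $F$ has an integer pencil if and only if the triangle system has a solution.
\end{proposition}

\subsection{A solution gives a pencil}\label{SS:forward}
Suppose that a solution gives $u_{js}$ the value $a_{js}\in O_k(\Z)$. Put
\[
h_0=I_{3k},\qquad h_j=\operatorname{diag}\bigl(I,\ a_{j1}^{-1},\ (a_{j1}a_{j2})^{-1}\bigr),\qquad Q=\sum_{j=0}^rh_j\otimes\pi_j.
\]
Then $Q$ is an orthogonal matrix on $\Q^3\otimes\Q^k\otimes\Q^q$, and $qQ$ is integral. For a matrix $B$ on $\Q^3\otimes\Q^q$, let $B'$ be its tensor product with the identity on the middle factor. Put $A_i=QB_i'Q^T$. These matrices are symmetric, and $F(A(\eta),\eta)=0$ by the Cayley--Hamilton theorem.

It remains to check integrality. For (a) and (b), the matrix $B_i'$ commutes with $Q$. For (e), we use the integrality of $qQ$. For (c) and (d), the $j$th equation gives
\[
QC_{js}'Q^T=(e_{s,s+1}\otimes a_{js}+e_{s+1,s}\otimes a_{js}^T)\otimes E_j,
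\]
and we apply \eqref{E-cong}.

\subsection{A pencil gives a solution}
We first show that the action of $G$ is determined by its traces.

\begin{lemma}\label{L:G}
Let $\rho\colon G\to O_{kq}(\Z)$ be a homomorphism with $\tr\rho(g)=k\tr g$ for all $g$. Then, after conjugation by a signed permutation matrix, $\rho(g)=I_k\otimes g$ for all $g$.
\end{lemma}
\begin{proof}
Let $c_j$ be a $3$-cycle and $\tau_j$ a transposition in the $j$th factor of $G$. Let $C=\langle c_1,\dots,c_r\rangle$. For $1\ne c\in C$, the matrix $\rho(c)$ has trace $0$. It has no diagonal entry $-1$, since its cube is $I$. So $C$ permutes the coordinate axes freely, in $k$ orbits.

Since $\tau_j$ inverts $c_j$, it fixes at most one axis in each of the $kq/3$ orbits of $\langle c_j\rangle$. But $\tr\rho(\tau_j)=kq/3$. Hence it fixes exactly one axis in each such orbit, and acts on that axis as $+1$. If an axis is fixed by $\tau_1,\dots,\tau_{j-1}$, then so are its images under $\langle c_j\rangle$, and one of these is also fixed by $\tau_j$. So each $C$-orbit contains an axis whose unit vectors are fixed by every $\tau_j$. The images of one such vector are permuted by $G$ in the same way as the standard basis of $\Z^q$.
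\end{proof}

Now let $A(\eta)$ be an integer pencil. As $F$ is irreducible, $A(\eta)$ has characteristic polynomial $F^k$ for some $k$. If $\eta\in\Q^m$ and $B(\eta)=0$, then $A(\eta)$ is symmetric and nilpotent, and so is zero. Hence there is a linear map
\[
\phi\colon\Sym_d(\Q)\to\Sym_{kd}(\Q),\qquad \phi(B_i)=A_i,
\]
with $\phi(I)=I$ and $\tr\phi(B)^n=k\tr B^n$ for all $B$ and $n$. Polarising the case $n=3$ gives $\tr\bigl(\phi(B)^2\phi(B^2)\bigr)=k\tr B^4$. Therefore
\[
\tr\bigl(\phi(B)^2-\phi(B^2)\bigr)^2=k\tr B^4-2k\tr B^4+k\tr B^4=0,
\]
and $\phi(B^2)=\phi(B)^2$. So $\phi$ respects the product $BB^*+B^*B$ of any two symmetric matrices $B,B^*$.

Such a map extends to $M_d(\Q)$, as Jacobson and Rickart \cite{JR} showed in greater generality. Indeed, the $f_{aa}=\phi(e_{aa})$ are orthogonal projections with sum $I$. For $a\ne b$, the matrix $w_{ab}=\phi(e_{ab}+e_{ba})$ equals both $f_{aa}w_{ab}+w_{ab}f_{aa}$ and $f_{bb}w_{ab}+w_{ab}f_{bb}$. So $w_{ab}=f_{ab}+f_{ba}$, where $f_{ab}=f_{aa}w_{ab}f_{bb}$. The identities $w_{ab}^2=f_{aa}+f_{bb}$ and $w_{ab}w_{bc}+w_{bc}w_{ab}=w_{ac}$, for distinct $a,b,c$, show that the $f_{ab}$ multiply like matrix units. We thus extend $\phi$ to an algebra homomorphism that commutes with transposition and multiplies traces by $k$.

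By (b), the $\phi(e_{ss}\otimes I)$ are symmetric integer idempotents. They are therefore diagonal, and divide the coordinates into three sets of size $kq$. By (a), the $\phi(I_3\otimes g)$ are signed permutation matrices for all $g\in G$, and they preserve these sets. Apply Lemma \ref{L:G} to each set. After conjugation by a signed permutation matrix, we may suppose that
\[
\phi(e_{ss}\otimes g)=e_{ss}\otimes I_k\otimes g\qquad(g\in G).
\]
By linearity the same holds with $E_j$ in place of $g$.

By (b) and (c), the matrix $M_{js}=\phi(\varepsilon_{js}e_{s,s+1}\otimes E_j)$ is integral. It is supported in block $(s,s+1)$, commutes with $G$, and is unchanged on multiplication by $I_{3k}\otimes\pi_j$. So Schur's lemma gives
\[
M_{js}=e_{s,s+1}\otimes a_{js}\otimes E_j
\]
for some $k\times k$ matrix $a_{js}$. This is integral because $E_j$ has an entry $-1$. From
\[
M_{js}M_{js}^T=\phi(e_{ss}\otimes E_j^2),\qquad M_{j1}M_{j2}M_{j3}=\varepsilon_j\phi(e_{11}\otimes E_j^3)
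\]
we obtain $a_{js}\in O_k(\Z)$ and $a_{j1}a_{j2}a_{j3}=\varepsilon_jI$.

Finally, suppose that $u_{js}$ and $u_{ls}$ are the same unknown. Then $M_{js}\equiv M_{ls}\pmod3$ by (d), so $a_{js}\equiv a_{ls}\pmod 3$ by \eqref{E-cong}. Since all entries are $0$ or $\pm1$, we have $a_{js}=a_{ls}$. So the $a_{js}$ form a solution, and Proposition \ref{P:pencil} is proved.

\section{From pencils to orders}\label{S:order}

Call an order $S$ \emph{admissible} if $S/2S$ has no nonzero nilpotent elements and, for every prime $\ell$, the $\Fb_\ell$-algebra $S\otimes\Fb_\ell$ is generated by one element. In this section we prove the following.

\begin{proposition}\label{P:order}
One can compute an admissible order $S\ne\Z$ that has a representation if and only if $F$ has an integer pencil.
\end{proposition}

For primes $11\le p_1<\dots<p_m$, to be chosen later, put
\[
\zeta_i=e^{2\pi\sqrt{-1}/p_i},\qquad\theta_i=\zeta_i+\zeta_i^{-1},\qquad y_i=2-\theta_i,\qquad\cO=\Z[\theta_1,\dots,\theta_m].
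\]
The rings $\Z[\theta_i]$ have coprime discriminants. So $\cO$ is their tensor product, and is the ring of integers of its field of fractions $K$. With $y=(y_1,\dots,y_m)$, our order will be
\[
S=\cO[t]/(F(t,y)).
\]
In this section, \emph{bounded} means bounded by a number computable from $B_1,\dots,B_m$ alone. We say that the primes are \emph{large} if they all exceed a suitable such number.

\subsection{Rigidity of charged paths}
Put $n_i=(p_i-1)/2$. By Lemma \ref{L:MS}, the characteristic polynomial of $P_{n_i}^-$ is the minimal polynomial of $\theta_i$. So $\theta_i\mapsto P_{n_i}^-$ is a representation of $\Z[\theta_i]$. An end vertex of the path generates $\Z^{n_i}$ as a $\Z[\theta_i]$-module, so this module is free of rank one. The tensor product $\rho_0$ of these representations is a representation of $\cO$, again on a free module of rank one. It follows that the integer symmetric matrices commuting with $I_k\otimes\rho_0(\cO)$ are exactly those obtained by applying $\rho_0$ to the entries of a matrix in $\Sym_k(\cO)$.

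\begin{lemma}\label{L:rigid}
Every representation $\rho$ of $\cO$ is conjugate, by a signed permutation matrix, to $I_k\otimes\rho_0$ for some $k$.
\end{lemma}
\begin{proof}
An indecomposable summand of $\rho(\theta_m)$ has size $jn_m$ and trace $-j$, for some $j\ge1$. By Lemma \ref{L:MS}, it is strongly equivalent to $P_{n_m}^-$. So we may suppose that $\rho(\theta_m)$ is a direct sum of copies of this matrix.

For $i<m$, the matrix $\rho(\theta_i)$ now comes from a symmetric matrix $Y_i$ over $\Z[\theta_m]$. Every Galois conjugate of $Y_i$ is real symmetric, and its eigenvalues are conjugates of $\theta_i$. So each entry $a$ of $Y_i$ has
\[
\house(a)\le2\cos(\pi/p_i)<2\cos(\pi/p_m).
\]
By Kronecker's theorem, $a=\omega+\omega^{-1}$ for a root of unity $\omega$. If $a$ were irrational, then comparison of conductors would show that $\omega$ has order $p_m$ or $2p_m$, and $a$ would have house $2\cos(\pi/p_m)$. Hence the $Y_i$ are integer matrices. They give a representation of $\Z[\theta_1,\dots,\theta_{m-1}]$, and the result follows by induction on $m$.
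\end{proof}

\subsection{Short lifts}
Let $\Lambda=\Z[z_1,\dots,z_m]/(z_1^{p_1}-1,\dots,z_m^{p_m}-1)$. For $u\in\Lambda$, let $\|u\|$ be the sum of the moduli of its coefficients, so that $\|uu'\|\le\|u\|\,\|u'\|$. Define homomorphisms $\ev$ and $\aug$ on $\Lambda$ by $\ev(z_i)=\zeta_i$ and $\aug(z_i)=1$. The next lemma is a simple form of ideas of Mann \cite{Ma} and Cassels \cite{Ca}.

\begin{lemma}\label{L:lift}
\textup{(i)} If $\ev(u)=0$ and $\|u\|<p_1$, then $u=0$.

\textup{(ii)} Each $a\in\Z[\zeta_1,\dots,\zeta_m]$ equals $\ev(u)$ for some $u$ with $\|u\|\le2^m\house(a)^2$.
\end{lemma}
\begin{proof}
(i) Write $u=\sum_xu_xz_m^x$, where $x$ runs modulo $p_m$ and the $u_x$ do not involve $z_m$. Since $\zeta_m$ has degree $p_m-1$ over $\Q(\zeta_1,\dots,\zeta_{m-1})$, all the $\ev(u_x)$ are equal. Some $u_x$ is zero, so all the $\ev(u_x)$ are zero. Now use induction on $m$.

(ii) For $b\in\prod\Z/p_i\Z$, there is a unique preimage $u_b$ of $a$ in which, for each $i$, no monomial has exponent $b_i$ on $z_i$. If $m=1$ and $a=\sum a_x\zeta^x$, then $u_b=\sum(a_x-a_b)z^x$. The average over $b$ of the sum of the squares of the coefficients of $u_b$ is then
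\[
\frac2p\Bigl(p\sum a_x^2-\bigl(\sum a_x\bigr)^2\Bigr)=\frac2p\Tr(a\bar a).
\]
For general $m$, this average and $\Tr(a\bar a)$ are quadratic forms in $a$, each the tensor product of the corresponding forms for the separate primes. So the average is $2^m\Tr(a\bar a)/(p_1\cdots p_m)\le2^m\house(a)^2$. As the coefficients are integers, some $u_b$ satisfies the required bound.
\end{proof}

Thus, when the primes are large, each $a\in\cO$ of bounded house has a unique preimage $\tilde a$ of bounded norm, its \emph{short lift}. For example, $\tilde y_i=2-z_i-z_i^{-1}$. By uniqueness, $\tilde a$ is \emph{even}, meaning that it is unchanged by each substitution $z_i\mapsto z_i^{-1}$. By part (i), a polynomial relation of bounded degree and with bounded coefficients, among boundedly many such elements, also holds among their short lifts.

\subsection{Unrolling}
We next replace boundedly many short lifts by power series, using the rectification principle of additive number theory \cite{BLR}.

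\begin{lemma}\label{L:unroll}
Let $\mathcal A\subset\Lambda$ be a set of boundedly many even elements of bounded norm. If the primes are large, there is an additive map $u\mapsto\hat u$, from the even elements of $\Lambda$ to $\Q[[\eta_1,\dots,\eta_m]]$, with the following properties:
\begin{enumerate}
\item[(i)] it sends $1$ to $1$, and preserves all products of at most $d$ elements of $\mathcal A$;
\item[(ii)] it sends $\tilde y_i$ to a series $\hat y_i=\eta_i+O(\eta_i^2)$;
\item[(iii)] setting $z_j=1$ in $u$ corresponds to setting $\eta_j=0$ in $\hat u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal E_i$ be the set of exponents of $z_i$ occurring in $\mathcal A$. Suppose that $p_i>(2d+1)^{|\mathcal E_i|}$. By the box principle there is $\lambda_i\not\equiv0\pmod{p_i}$ such that the absolutely least residue $r_i(x)$ of $\lambda_ix$ has $|r_i(x)|<p_i/(2d)$ for all $x\in\mathcal E_i$. The function $r_i$ is odd, has $r_i(1)\ne0$, and is additive on sums of at most $d$ elements of $\mathcal E_i$. Extend additively the map
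\[
z_1^{x_1}\cdots z_m^{x_m}\mapsto\exp\Bigl(\sqrt{-1}\,\sum_i\frac{r_i(x_i)}{r_i(1)}\,\tau_i\Bigr).
\]
An even element goes to an integer combination of products of cosines, and so to a power series over $\Q$ in the variables $\eta_i=\tau_i^2$. In particular $\tilde y_i$ goes to $2-2\cos\tau_i$. The three properties follow.
\end{proof}

\subsection{Recovering the pencil}
All conjugates of the $y_i$ lie in $(0,4)$. So the roots of all conjugates of $F(t,y)$ are real and bounded. The following irreducibility statement is in the spirit of \cite{DZ}.

\begin{lemma}\label{L:irred}
If the primes are large, then $F(t,y)$ is irreducible over $K$, and so $S$ is an order.
\end{lemma}
\begin{proof}
Suppose that $F(t,y)$ is a product of monic factors of degrees $d_1,d_2>0$. Their coefficients lie in $\cO$ and have bounded house. Take short lifts, and apply Lemma \ref{L:unroll} to these and the $\tilde y_i$. We obtain $F(t,\hat y)=F_1F_2$, where $F_j\in\Q[[\eta]][t]$ is monic of degree $d_j$.

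Now take homogeneous parts of lowest total degree in $(t,\eta)$. On the left we get $F(t,\eta)$, of degree $d_1+d_2$. The lowest part of $F_j$ has degree at most $d_j$, and hence exactly $d_j$. This contradicts Lemma \ref{L:F}.
\end{proof}

\begin{lemma}\label{L:recover}
If the primes are large, then $S$ has a representation if and only if $F$ has an integer pencil.
\end{lemma}
\begin{proof}
Given an integer pencil, apply Lemma \ref{L:tower} to $\rho_0$ and the matrix $\sum y_iA_i$.

Conversely, suppose that $S$ has a representation. By Lemma \ref{L:rigid}, the image of $t$ comes from a matrix $A\in\Sym_k(\cO)$ with $F(A,y)=0$. We have no control over $k$, but none of our bounds will depend on it. The conjugates of $A$ are real symmetric with bounded eigenvalues, so their rows have bounded length. In particular the entries of $A$ have bounded house. The conjugates of a nonzero algebraic integer have mean square at least $1$, so each row of $A$ has boundedly many nonzero entries.

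Let $\tilde A$ be the matrix of short lifts. The entries of $F(\tilde A,\tilde y)$ have bounded norm, so Lemma \ref{L:lift}(i) gives
\begin{equation}\label{E-lift}
F(\tilde A,\tilde y)=0.
\end{equation}
Applying $\aug$, we find that the symmetric integer matrix $\aug(\tilde A)$ has zero $d$th power. Hence $\aug(\tilde A)=0$.

Let $\tilde A^{(i)}$ be obtained from $\tilde A$ by setting $z_j=1$ for all $j\ne i$. Its entries are even and are killed by $\aug$, so they are integer combinations of the elements $2-z_i^x-z_i^{-x}$. Hence $\ev(\tilde A^{(i)})=y_iM_i$, with $M_i\in\Sym_k(\Z[\theta_i])$. By \eqref{E-lift} and the homogeneity of $F$, the matrix $M_i$ satisfies the characteristic polynomial of $B_i$. So its entries have bounded house too. Let $\tilde M_i$ be its matrix of short lifts. Another application of Lemma \ref{L:lift}(i) gives
\begin{equation}\label{E-M}
\tilde A^{(i)}=\tilde y_i\tilde M_i.
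\end{equation}
Define $A_i=\aug(\tilde M_i)\in\Sym_k(\Z)$. This has a zero entry wherever $A$ does. We claim that $A(\eta)=\sum\eta_iA_i$ is an integer pencil.

Fix a position $(a,b)$. The $(a,b)$ entry of \eqref{E-lift} is a homogeneous relation of degree $d$ among the $\tilde y_i$ and the entries of $\tilde A$ met on walks of length at most $d$ from $a$. There are boundedly many such entries. Apply Lemma \ref{L:unroll} to them, to the corresponding entries of all the $\tilde M_i$, and to the $\tilde y_i$. By part (iii) of that lemma, each of these entries of $\tilde A$ becomes a series with no constant term. By (iii) and \eqref{E-M}, the coefficient of $\eta_i$ in this series is the corresponding entry of $A_i$. So the part of degree $d$ of the resulting relation says that the $(a,b)$ entry of $F(A(\eta),\eta)$ is zero. The unrolling depends on $(a,b)$, but the $A_i$ do not, and the claim follows.
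\end{proof}

\subsection{Choosing the primes}

\begin{lemma}\label{L:primes}
The primes can be chosen, with $p_1$ as large as we please, so that the norm of $\Delta(y)$ is coprime to $2p_1\cdots p_m$. The algebras $S\otimes\Fb_\ell$ then have the properties required for admissibility.
\end{lemma}
\begin{proof}
Put $\Delta_j=\Delta(y_1,\dots,y_j,\eta_{j+1},\dots,\eta_m)$. We choose the primes in turn so that:
\begin{enumerate}
\item[(1)] $\Delta_j$ remains nonzero when any one of its variables is set to $0$;
\item[(2)] $\Delta_j$ remains nonzero under every homomorphism $\Z[\theta_1,\dots,\theta_j]\to\Fb_\ell$, for $\ell\in\{2,p_1,\dots,p_j\}$.
\end{enumerate}
For $j=0$ this is Lemma \ref{L:F}. We show that all but finitely many primes $p$ will serve as $p_{j+1}$.

A nonzero polynomial vanishes identically for only finitely many values of one of its variables. This gives (1). It also gives (2) for $\ell\ne p$: there are finitely many homomorphisms to extend, and $y_{j+1}$ is sent to $2-\omega-\omega^{-1}$ with $\omega$ of order $p$, a value that determines $p$. For $\ell=p$, the element $y_{j+1}$ is sent to $0$. By (1), setting $\eta_{j+1}=0$ in $\Delta_j$ leaves a nonzero coefficient, and it suffices that $p$ does not divide its norm. At $j=m$, condition (2) is the first assertion.

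If $\ell$ is not one of the $p_i$, then $\cO\otimes\Fb_\ell$ is a product of copies of $\Fb_\ell$. So $S\otimes\Fb_\ell$ is a product of algebras $\Fb_\ell[u]/(u^n)$. For $\ell=2$ all the exponents $n$ are $1$, since $\Delta(y)$ is a unit modulo $2$. If $\ell=p_i$, then $\cO\otimes\Fb_\ell$ is a product of copies of $\Fb_\ell[u]/(u^{n_i})$. By Hensel's lemma, $F(t,y)$ splits over each copy into comaximal linear factors, so $S\otimes\Fb_\ell$ has the same form. Finally, any finite product of algebras $\Fb_\ell[u]/(u^n)$ is generated by one element, by the Chinese remainder theorem.
\end{proof}

The lower bound on the primes in Lemmas \ref{L:irred} and \ref{L:recover} is computable, and the condition in Lemma \ref{L:primes} can be tested. So suitable primes can be found by a search. This completes the proof of Proposition \ref{P:order}.

\section{From orders to polynomials}\label{S:mono}

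\begin{proposition}\label{P:mono}
Let $S\ne\Z$ be an admissible order, with field of fractions $L$. One can compute a monic $h\in S[x]$, irreducible over $L$, and a symmetric matrix $X$ over $S$ with $h(X)=0$, such that $S[x]/(h)$ is generated as a ring by the class of $x$.
\end{proposition}

The stated properties of a pair $(h,X)$ can be tested, so we need only prove existence. We shall take $h=H+Wg-MV$, where $H,W,V\in\Z[x]$, $g\in S[x]$ and $M\in\Z$. The first two terms make $x$ a generator, and the last makes a symmetric matrix possible.

\subsection{The polynomials $g$, $W$ and $H$}

\begin{lemma}\label{L:g}
There are $g\in S[x]$ and a nonconstant primitive $W\in\Z[x]$, with positive leading coefficient and distinct real roots, such that $W^NS\subseteq\Z[x,g]$ for some $N$.
\end{lemma}
\begin{proof}
Fix a $\Z$-basis of $S$, of size $n$. For $g\in S[x]$, let $W_g\in\Z[x]$ be the determinant of the coordinates of $1,g,\dots,g^{n-1}$. By Cramer's rule, $W_gS\subseteq\Z[x,g]$. Also $W_g$ is a nonzero constant times $\prod(g^\sigma-g^{\sigma'})$, taken over the pairs of distinct embeddings of $L$.

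Choose $\beta\in S$ with $L=\Q(\beta)$, so that $W_\beta$ is a nonzero integer. By admissibility, $W_g$ is a nonzero polynomial in the coordinates of $g$ modulo every prime $\ell$. It therefore cannot vanish for all choices of these coordinates from given infinite subsets of $\mathbb F_\ell[x]$. By the Chinese remainder theorem, there is $g_0\in\beta+xS[x]$ with $W_{g_0}\not\equiv0\pmod\ell$ for every prime $\ell$ dividing $W_\beta$.

Put $w=x(x-1)\cdots(x-\deg g_0)$ and $g=g_0+bW_\beta\beta w$, where $b$ is a large integer. Then $W_g(0)=W_\beta$ and $W_g\equiv W_{g_0}\pmod{W_\beta}$, so $W_g$ is primitive. As $b\to\infty$, each $(g^\sigma-g^{\sigma'})/b$ tends to a nonzero multiple of $w$, of the same degree. So for large $b$ all the roots of $W_g$ are real. Take $W$ to be the product of the distinct irreducible factors of $W_g$, with the appropriate sign.
\end{proof}

The next fact goes back to Skolem; see \cite{CR}.

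\begin{lemma}\label{L:H}
There are monic $H\in\Z[x]$, of arbitrarily large degree, such that $H$ and $W$ generate the unit ideal of $\Z[x]$.
\end{lemma}
\begin{proof}
Let $W^*(x_0,x_1)$ be the homogenisation of $W$, with $x=x_1/x_0$. The primitive squarefree form $x_0W^*$ defines a closed subscheme of $\mathbb P^1_\Z$ that is finite over $\Z$. It is the spectrum of a subring of finite index in a product of rings of integers, so its Picard group is finite. Hence there are arbitrarily large $n$ for which the restriction of $\mathcal O_{\mathbb P^1}(n)$ to this subscheme has a nowhere vanishing section. For $n\ge\deg W$ this section lifts to a form of degree $n$, since $H^1(\mathbb P^1_\Z,\mathcal O_{\mathbb P^1}(n-\deg W-1))=0$. This form has no zero in common with $x_0W^*$ in any characteristic. Dehomogenising it gives $\pm H$.
\end{proof}

\subsection{A path that separates the roots of $W$}
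By a \emph{gap} of a symmetric matrix we mean an open interval between two consecutive eigenvalues.

\begin{lemma}\label{L:Y}
For all sufficiently large $\nu$, one can add even integers to the diagonal entries of $P_\nu^-$ to obtain a matrix $Y$ such that each root of $W$ lies in a gap of $Y$, and no gap contains two of them.
\end{lemma}
\begin{proof}
Suppose that $T$ consecutive diagonal entries of $Y$ equal $b$, and let $\mu=b+2\cos\kappa$. Take the vector with entries $e^{\sqrt{-1}j\kappa}$ in these positions $j$ and zeros elsewhere. It has length $\sqrt T$, and $Y-\mu I$ sends it to a vector of length at most $2$. So $Y$ has an eigenvalue within $2/\sqrt T$ of $\mu$. By using long runs of enough different even integers $b$, we can therefore make the eigenvalues as dense as we please in any given bounded interval, whatever the other diagonal entries are.

It remains to prevent roots of $W$ from being eigenvalues. Let $D,D_1,D_2$ be the characteristic polynomials of $Y$ and of the matrices obtained by deleting its last one or two rows and columns. If $a$ is the last diagonal entry, then
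\begin{equation}\label{E-rec}
D=(x-a)D_1-D_2.
\end{equation}
Applied repeatedly, this recurrence shows that $D$ and $D_1$, and likewise $D_1$ and $D_2$, generate the unit ideal of $\Z[x]$. So each root of $W$ excludes at most one value of $a$.
\end{proof}

Choose $H$ and $Y$ with $\deg H=\nu+1>\deg(Wg)$, and keep the notation $D,D_1$. Multiply $W$ by one integer linear factor, with positive leading coefficient, for each gap of $Y$ that does not contain a root of $W$. This gives $V=WV_1$, of degree $\nu-1$, with exactly one root in each gap. We choose the new roots so that they are not roots of $H+Wg$. As $H$ and $W$ have no common root, $V$ is then coprime to $H+Wg$.

By the strict interlacing of $D$ and $D_1$, the polynomial $D_1$ also has exactly one root in each gap. So $V/D_1$ is positive at every eigenvalue of $Y$. Moreover $D_1(Y)$ is a unit of $\Z[Y]$, by the proof of Lemma \ref{L:Y}.

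\subsection{Sums of squares}
Let $R=S[Y]\cong S[x]/(D)$, a commutative ring of symmetric matrices over $S$. Then $R\otimes\Q$ is a product of totally real fields. Since $S$ is admissible and $D$ has odd discriminant, $R/2R$ is a product of finite fields. Define elements of $R$ by
\[
u_0=V(Y)D_1(Y)^{-1},\qquad u_1=-(H+Wg)(Y)\,D_1(Y)^{-1}.
\]
We have just seen that $u_0$ is totally positive.

\begin{lemma}\label{L:sos}
The element $Mu_0+u_1$ is a sum of squares in $R$ for all $M$ in some infinite arithmetic progression of positive integers.
\end{lemma}
\begin{proof}
A totally positive element of a number field is a sum of squares \cite{Si}. So each totally positive element of $R$ has a positive integer multiple that is a sum of squares in $R$. Every element of $R/2R$ is a square, so $u_1=a^2+2b$ with $a,b\in R$. Choose $M_0>0$ such that $M_0u_0-b^2-1$ is totally positive. Then choose $j,j'\ge1$ such that $j(M_0u_0-b^2-1)$ and $j'u_0$ are sums of squares. The identity
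\[
jM_0u_0+u_1=j(M_0u_0-b^2-1)+(j-1)(b^2+1)+a^2+(b+1)^2
\]
shows that we can take $M=jM_0+j'\mu$ for any integer $\mu\ge0$.
\end{proof}

With $M=jM_0+j'\mu$, the polynomial
\[
h=H+Wg-MV
\]
is linear in $\mu$, with coprime coefficients. So it is irreducible in $L[\mu,x]$. By Hilbert's irreducibility theorem for number fields \cite[Chapter 9]{La}, there is a positive rational integer $\mu$ for which $h$ is irreducible over $L$. We fix such a value. Note that $h$ is monic of degree $\nu+1$.

\subsection{The matrix $X$}
We now border $Y$. Bordered matrices with a prescribed characteristic polynomial appear in \cite{Fi}, and the use of sums of squares to obtain integer entries is in the spirit of \cite{Es,Sa}. Anticommuting matrices will keep out unwanted eigenvalues.

Write $h=(x-c)D-\psi$, with $c\in S$, $\psi\in S[x]$ and $\deg\psi<\nu$. Then
\[
u:=\psi(Y)D_1(Y)^{-1}=Mu_0+u_1=v_1^2+\dots+v_l^2
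\]
for some $v_1,\dots,v_l\in R$. Let $\mathbf e$ be the last standard basis vector of $\Z^\nu$. By Cramer's rule, $\mathbf e^T(xI-Y)^{-1}\mathbf e=D_1/D$. So the spectral theorem and partial fractions give
\begin{equation}\label{E-res}
\mathbf e^Tu\,(xI-Y)^{-1}\mathbf e=\sum_{D(\xi)=0}\frac{\psi(\xi)}{D'(\xi)(x-\xi)}=\frac{\psi(x)}{D(x)}.
\end{equation}

The symmetric integer matrices
\[
Z_j=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(j-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes I_2^{\otimes(l-j)}\qquad(1\le j\le l)
\]
have size $2^l$, have square $I$, and anticommute in pairs. Hence $U=\sum v_j\otimes Z_j$ is symmetric, commutes with $Y\otimes I$, and has $U^2=u\otimes I$. Put
\[
X=\begin{pmatrix}cI&(\mathbf e^T\otimes I)U\\U(\mathbf e\otimes I)&Y\otimes I\end{pmatrix}.
\]
Taking a Schur complement and using \eqref{E-res}, we get
\[
\det(xI-X)=D^{2^l}\Bigl(x-c-\frac\psi D\Bigr)^{2^l}=h^{2^l}.
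\]
As $X$ is real symmetric, it follows that $h(X)=0$.

\subsection{The generator}
Let $\alpha$ be a root of $h$, so that $S[x]/(h)\cong S[\alpha]$. Then
\[
H(\alpha)=W(\alpha)\bigl(MV_1(\alpha)-g(\alpha)\bigr).
\]
Since $H$ and $W$ generate the unit ideal, $W(\alpha)$ is an algebraic unit. The inverse of an algebraic unit is an integer polynomial in that unit, so $W(\alpha)^{-1}\in\Z[\alpha]$. The last displayed equation now shows that $g(\alpha)\in\Z[\alpha]$. By Lemma \ref{L:g},
\[
S\subseteq W(\alpha)^{-N}\Z[\alpha,g(\alpha)]=\Z[\alpha].
\]
Thus $S[\alpha]=\Z[\alpha]$. This completes the proof of Proposition \ref{P:mono}.

\section{Proofs of Theorems \ref{T-undec}--\ref{T-almost}}

We begin with Theorem \ref{T-group}. Given $\Gamma$ and $\gamma$, apply Lemma \ref{L:tri} and Propositions \ref{P:pencil} and \ref{P:order}. They produce an admissible order $S$ that has a representation if and only if $\gamma$ survives. Apply Proposition \ref{P:mono} to $S$, and let $f$ be the minimal polynomial over $\Q$ of a root $\alpha$ of $h$. Each conjugate of $h$ is irreducible over its field and annihilates a real symmetric matrix, so all the roots of $f$ are real.

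If $S$ has a representation, then so does $\Z[\alpha]\cong S[x]/(h)$, by Lemma \ref{L:tower}. Conversely, a representation of $\Z[\alpha]$ restricts to one of its subring $S$. This proves Theorem \ref{T-group}.

Slobodskoi's theorem states that there is a finitely presented group for which no algorithm can decide whether a given word survives (\cite{Slb}; see \cite[Theorem 2.1]{BW}). This gives the first part of Theorem \ref{T-undec}. If $A$ is symmetric and $f(A)=0$, then the entries of $A$ are bounded by the largest modulus of a root of $f$. So a computable bound for the size of $A$ would reduce the problem to a finite search. This gives the second part.

For Theorem \ref{T-int}, take $f$ as in Theorem \ref{T-undec}. Compute rational intervals around its roots on which $|f|<1$. If an integer symmetric matrix $A$ has all its eigenvalues in these intervals, then $f(A)$ is an integer matrix of operator norm less than $1$, and so is zero. Hence such an $A$ exists if and only if $f$ is the minimal polynomial of an integer symmetric matrix.

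For Theorem \ref{T-almost}, let $\Gamma$ be a finitely presented soluble group that is not residually finite; such groups were constructed by Abels \cite{Ab}. Choose $\gamma\ne1$ that does not survive, and let $f$ be the polynomial constructed above. It is not the minimal polynomial of an integer symmetric matrix.

Now carry out the construction in the proof of Lemma \ref{L:tri} with $\Gamma$ itself in place of a finite quotient. This solves the triangle system in infinite signed permutation matrices, indexed by the set $\Omega$ of finite subsets of $\Gamma$. Neither Section \ref{SS:forward} nor Lemma \ref{L:tower} uses the finiteness of the index set. So we obtain a symmetric integer matrix $X$, indexed by $\Omega\times\{1,\dots,b\}$ for some $b$, with $f(X)=0$. Each of its $b^2$ blocks is an integer linear combination of words in $v$, $w$ and the generators of $\Gamma$. This proves (i).

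These words permute the coordinate axes through the action on $\Omega$ of the wreath product $(\Z/2\Z)\wr\Gamma$, which is finitely generated and soluble, and hence amenable. So there are nonempty finite sets $\Omega_n\subset\Omega$ such that each fixed word moves only $o(|\Omega_n|)$ points of $\Omega_n$ out of $\Omega_n$. Let $X_n$ be the principal submatrix of $X$ on $\Omega_n\times\{1,\dots,b\}$. Since $X$ is a bounded self-adjoint operator with $f(X)=0$, the eigenvalues of $X_n$ lie between the least and greatest roots of $f$. All but $o(|\Omega_n|)$ rows of $f(X_n)$ agree with those of $f(X)$, and so are zero. Hence $f(X_n)$ has rank $o(|\Omega_n|)$. This rank is the number of eigenvalues of $X_n$ that are not roots of $f$, which proves (ii).

\section{Final remarks}

\subsection{The need for signs}
For non-negative integer symmetric matrices, and in particular for graphs, the problem is decidable. If such a matrix is indecomposable and satisfies $f$, then its graph has diameter less than $\deg f$, and its degrees are bounded in terms of the roots of $f$. So there are only finitely many possible summands, and they can be listed. With signs this argument fails already for $x^2-4$, because of the toral tesselations $T_{2k}$ of \cite{MS1}. Our matrices have large entries, and we do not know whether Theorem \ref{T-undec} holds for adjacency matrices of signed graphs.

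\subsection{Determinantal representations}
Lemma \ref{L:tri} and Proposition \ref{P:pencil} have a consequence of their own. Given $F=\det(tI-\sum\eta_iB_i)$ with rational symmetric $B_i$, it is undecidable whether some power of $F$ has such an expression with integer symmetric matrices.

\subsection{Fixed degree}
The degrees of our polynomials are very large, and grow with the length of $\gamma$. We have therefore said nothing about the problem in any fixed degree. In particular, our results do not bear on degree $5$, the case of the conjecture of Estes and Guralnick left open in \cite{MY2}.

\end{document}
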